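\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Nt}{\mathcal{N}_{\mathrm{triv}}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}

\title{Channels of energy as a Toeplitz problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Addressing a question suggested by the description of the wave operator as a Toeplitz operator modulo compacts, due to Kellendonk, Richard, Alexander and Rennie, we classify the solutions of the wave equation with a short range potential that emit no radiation outside a light cone. The dimension is odd, and the potential need not be small or symmetric. It follows that the channel of energy inequality always holds for a pair of cones, that it can fail for one cone, and that Newton's three-dimensional Marchenko equation can fail to be uniquely solvable in the absence of bound states.
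\end{abstract}

\section{Introduction}

The channel of energy method rests on the fact that a free wave in odd dimension $d$ cannot stay inside a light cone. If $u$ has Cauchy data $f\in\dot H^1\times L^2$ and $a\in\R^d$, then \cite{DKM12}
\[
E_a(u):=\sum_\pm\lim_{t\to\pm\infty}\int_{|x-a|>|t|}|\nabla_{t,x}u|^2\,dx=\|f\|^2 .
\]
In this paper we find what replaces this identity for the equation
\begin{equation}\label{eq:wave}
\partial_t^2u+Hu=0,\qquad H=-\Delta+V,
\end{equation}
where $V$ is any bounded real potential that is $O(|x|^{-\rho})$ for some $\rho>2$. We prove that a solution with $E_a(u)=0$ is a polynomial in $t$ outside the cone, and that the inequality $\|f\|^2\le CE_a(u)$ holds exactly when
\begin{equation}\label{eq:crit}
H\phi=0\ \text{ and }\ |x-a|^{-n-1}\phi\in L^2(\R^d)\quad\Longrightarrow\quad\phi=0,\qquad n=0,1,2,\dots
\end{equation}
Roughly, no zero energy solution may vanish at $a$ to an order higher than its order of growth at infinity. Whether or not \eqref{eq:crit} holds, any two points $a\ne b$ satisfy
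\begin{equation}\label{eq:two}
\dist(f,\Nt)^2\le C\big(E_a(u)+E_b(u)\big),
\end{equation}
where $\Nt$ consists of the data of the obvious solutions $A+tB$ with $HA=HB=0$.

Inequalities of this kind were introduced by Duyckaerts, Kenig and Merle. In \cite{DKM20} they treated the linearisation of the energy-critical wave equation at its ground state, and at Lorentz transforms of it, with the vertex of the cone at the centre of the soliton. That estimate is a main ingredient of radial soliton resolution in odd dimensions \cite{DKM23}. Its proof uses the spherical symmetry of the ground state. For large potentials without symmetry, the results known to us need a further hypothesis on the solution: a dominant growing mode in \cite{JLSX}, or decay at null infinity at a rate depending on the size of $V$ in \cite{AS}. Inequality \eqref{eq:two} needs neither, and it covers the linearisation at every stationary solution. We also show that one cone suffices for the ground state wherever the vertex is placed. In contrast, on $\R^3$ every smooth compactly supported potential with a bound state and no zero mode has vertices where one cone is not enough.

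The same question has an older form in inverse scattering. Newton \cite{Ne80,Ne89} recovers a potential on $\R^3$ from its scattering matrix by solving a generalised Marchenko equation at each point $a$. The method requires that equation to be uniquely solvable, and the construction of his Jost operator requires the partial indices of the scattering matrix to vanish when there are no bound states; see \cite{AvdM,Ne90}. Both conditions hold for weak potentials. As far as we know, it has remained open whether they hold for all potentials without bound states. We show that the vanishing of the partial indices is equivalent to \eqref{eq:crit}, and that both conditions fail for an open set of potentials which contains a smooth non-negative one.

Our Toeplitz formulation parallels the formula $W_-=\Id+\varphi(D)(S-\Id)+K$ for the Schr\"odinger wave operator \cite{AR,KR}, in which $D$ generates dilations and $K$ is compact. Alexander and Rennie \cite{AR} use it to identify $W_-$ with a Toeplitz operator modulo compacts, so that Levinson's theorem computes an index; see also \cite{ACLR}. For the wave equation we obtain
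\[
RW_-=\Id+P(S-\Id),
\]
where $P$ is a Hardy projection, $\|Rf\|^2=E_a(u)$ and $R-\Id$ is compact. Both problems above concern the kernel of the Toeplitz operator $PSP$, which the index does not see. The new point is that the compact part of the problem is triangular with respect to polynomials in time, and that each diagonal block is a function of $D$ plus a relatively compact term.

Several tools are borrowed. Polynomial non-radiative solutions of the free equation appear in \cite{KLLS,CL}. The weighted theory of the Laplacian is that of \cite{LM}, and our use of a nest of invariant subspaces goes back to Ringrose \cite{Ri}. The repulsive example adapts the interlocking rings which Briane, Milton and Nesi \cite{BMN} used to reverse the sign of a Jacobian in conductivity.

Section \ref{sec:prelim} fixes notation and constructs $R$. In Section \ref{sec:form} we prove the classification and inequality \eqref{eq:two}. Section \ref{sec:exc} decides when one cone is enough, and Section \ref{sec:newton} treats Newton's equation.

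\section{Preliminaries on exterior energy}\label{sec:prelim}

\subsection{Standing assumptions and notation}

The dimension $d\ge3$ is odd. The potential is real and measurable, and with $\langle x\rangle=(1+|x|^2)^{1/2}$ it satisfies
\begin{equation}\label{eq:ass}
|V(x)|\le C\langle x\rangle^{-\rho}\quad\text{for some }\rho>2 .
\end{equation}
The space $\dot H^1$ consists of the $g$ with $\nabla g\in L^2$ and $|x|^{-1}g\in L^2$. Its norm is $\|\nabla g\|$, and Hardy's inequality gives $\||x|^{-1}g\|\le2\|\nabla g\|$. Each $f$ in the energy space $\E=\dot H^1\times L^2$ is the Cauchy data of a unique solution $u$ of \eqref{eq:wave}. We write
\[
\Box=\partial_t^2-\Delta,\qquad L^1L^2=L^1(\R,L^2(\R^d)),\qquad \Omega_a=\{(t,x):|x-a|>|t|\}.
\]
The light cone joining a point of $\Omega_a$ to the plane $t=0$ is a compact subset of $\Omega_a$. So a solution with locally finite energy in $\Omega_a$ is determined there by its data on $\R^d\setminus\{a\}$ and its source in $\Omega_a$. We refer to this as finite speed of propagation.

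\begin{defn}
A solution is \emph{non-radiative at the vertex $a$} if $E_a(u)=0$, and $\N(a)\subset\E$ is the space of data of such solutions of \eqref{eq:wave}. For integers $n\ge0$ we put
\[
\Z_n(a)=\{\phi:\ H\phi=0\text{ in }\R^d,\ |x-a|^{-n-1}\phi\in L^2(\R^d)\}.
\]
A \emph{zero mode} is a solution of $H\phi=0$ in $\dot H^1$, that is, an element of $\Z_0(a)$. We put $\Nt=\{(A,B)\in\E:HA=HB=0\}$, and call $a$ \emph{exceptional} if $\N(a)\ne\Nt$.
\end{defn}

If there are no zero modes other than $0$, then $\Nt=0$. Assumption \eqref{eq:ass} is invariant under translations. We therefore take $a=0$ when convenient, and then omit $a$ from the notation.

\subsection{Free waves and sources}

Let $U(t)$ be the free wave group on $\E$. The only property of odd dimensions needed in this section is the following standard one.

\begin{lemma}[{\cite[Chapter IV]{LP}; see also \cite{DKM12,CL}}]\label{lem:free}
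There is a unitary identification of $\E$ with $L^2(\R_s\times\Sf^{d-1})$, the translation representation, in which $U(t)$ is translation in $s$. If $P$ is multiplication by the indicator function of $\{s>0\}$, then the free wave $u$ with data $f$ satisfies
\[
\lim_{t\to+\infty}\int_{|x|>|t|}|\nabla_{t,x}u|^2=\|Pf\|^2,\qquad
\lim_{t\to-\infty}\int_{|x|>|t|}|\nabla_{t,x}u|^2=\|(\Id-P)f\|^2 .
\]
\end{lemma}

Let $F\in L^1L^2$, and let $\Box u=F$ with data $f$. As $t\to\pm\infty$ the solution is asymptotic in energy norm to the free wave with data $f_\pm=f+\int_0^{\pm\infty}U(-t)(0,F(t))\,dt$. Define $J:L^1L^2\to\E$ by
\begin{equation}\label{eq:J}
f+JF=Pf_++(\Id-P)f_- .
\end{equation}
Then $\|J\|\le1$ and $E(u)=\|f+JF\|^2$. Hence $\Box u=F$ has exactly one non-radiative solution with data in $\E$, the one with data $-JF$. We denote it by $\G F$. It satisfies
\[
\sup_t\|\nabla_{t,x}\G F(t)\|\le2\|F\|_{L^1L^2}.
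\]

\subsection{The exterior wave operator}

We work in the Hilbert space $X=L^2(\Omega,\langle x\rangle^{-\rho-1}\,dt\,dx)$.

\begin{lemma}\label{lem:X}
The map $w\mapsto1_\Omega Vw$ is bounded from $X$ to $L^1L^2$. The functions with $w(t)\in\dot H^1$ and $\|\nabla_{t,x}w(t)\|\le1$ for all $t$ restrict to a relatively compact subset of $X$.
\end{lemma}
\begin{proof}
On $\Omega$ we have $|V|\le C\langle t\rangle^{(1-\rho)/2}\langle x\rangle^{-(\rho+1)/2}$, and $\langle t\rangle^{(1-\rho)/2}\in L^2(\R)$. The first claim follows from the Cauchy--Schwarz inequality.

For the second, Hardy's inequality bounds the contribution of $\{|x|>r\}$ to $\|w\|_X^2$ by $C\int\max(r,|t|)^{1-\rho}\,dt=O(r^{2-\rho})$. On $\{|t|<r,\ |x|<r\}$ the functions are bounded in $H^1$, so Rellich's theorem applies.
\end{proof}

\begin{lemma}\label{lem:R}
There is an operator $R$ on $\E$ with $R-\Id$ compact such that $E(u)=\|Rf\|^2$ for the solution of \eqref{eq:wave} with data $f$. In particular $\N=\ker R$ is finite dimensional, and $\dist(f,\N)^2\le CE(u)$.
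\end{lemma}
\begin{proof}
Let $\tilde u$ solve $\Box\tilde u=-1_\Omega V\tilde u$ with data $f$. It agrees with $u$ in $\Omega$. Since
\[
\|1_\Omega V\tilde u(t)\|\le C\langle t\rangle^{1-\rho}\|\nabla\tilde u(t)\|,
\]
Gronwall's inequality gives $\sup_t\|\nabla_{t,x}\tilde u(t)\|\le C\|f\|$. By Lemma \ref{lem:X} the map $f\mapsto1_\Omega Vu$ is compact from $\E$ to $L^1L^2$. Put $Rf=f-J(1_\Omega Vu)$ and use \eqref{eq:J}.
\end{proof}

\section{The form of non-radiative solutions}\label{sec:form}

It remains to identify $\N(a)$. The two main results of this section do so for one cone and for two.

\begin{thm}\label{thm:main}
Let $d\geq3$ be odd, let $V$ satisfy \eqref{eq:ass} and let $a\in\R^d$.
\begin{enumerate}
\item Every non-zero solution of \eqref{eq:wave} that is non-radiative at $a$ is a polynomial in $t$ on $\Omega_a$. Its degree $n$ satisfies $\Z_n(a)\ne0$ and $n\le2\||x-a|^2V\|_\infty$.
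\item There is such a solution that is even (respectively odd) in $t$ if and only if $\Z_n(a)\neq0$ for some even (respectively odd) $n$.
\item We have $\dim\N(a)\le\sum_n\dim\Z_n(a)$.
\end{enumerate}
In particular, an estimate $\|f\|^2\le CE_a(u)$ holds on $\E$ if and only if all the spaces $\Z_n(a)$ are zero.
\end{thm}

\begin{thm}\label{thm:two}
Let $d\geq 3$ be odd, let $V$ satisfy \eqref{eq:ass} and let $a\neq b$. Then $\N(a)\cap\N(b)=\Nt$, and \eqref{eq:two} holds for all $f\in\E$ with a constant depending on $V$, $a$ and $b$.
\end{thm}

The proof has three steps. We first invert the Laplacian on a scale of weighted spaces by means of functions of the dilation generator. We then use these inverses to compute $\G$ on polynomials in time. Finally, compactness shows that polynomials account for everything.

\subsection{The Hamiltonian as a function of dilation}

Let $D=-i(x\cdot\nabla+\frac d2)$ be the generator of dilations and let $\Lambda=(-\Delta_{\Sf^{d-1}}+\frac{(d-2)^2}4)^{1/2}$. The eigenvalues of $\Lambda$ are $\kappa_\ell=\ell+\frac{d-2}2$ for $\ell\ge0$. None of them is an integer. On $\R^d\setminus\{0\}$ we have $-|x|^2\Delta=-(iD-1)^2+\Lambda^2$, and therefore
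\begin{equation}\label{eq:conj}
|x|^{n+1}H|x|^{1-n}=(D+in)^2+\Lambda^2+|x|^2V,\qquad n\in\mathbb Z .
\end{equation}
For $n\ge0$ define
\[
\Y_n=\{F:|x|^{n+1}F\in L^2\},\qquad
\D_n=\{\psi:|x|^{n-1}\psi\in L^2,\ \Delta\psi\in\Y_n\}.
\]
Here derivatives are taken in $\R^d\setminus\{0\}$, so elements of $\D_n$ may have poles at the vertex. Note that $\D_{n+2}\subset\Y_n$. We write $H_n$ for $H$ regarded as a map $\D_n\to\Y_n$.

\begin{lemma}\label{lem:dil}
Let $n\ge0$.
\begin{enumerate}
\item The map $-\Delta:\D_n\to\Y_n$ is an isomorphism, and $|x|^n\nabla\psi\in L^2$ for $\psi\in\D_n$.
\item The operator $H_n$ is Fredholm of index zero. Its range consists of the $F\in\Y_n$ with $\int F\bar\phi=0$ for all $\phi\in\Z_n$. In particular $\dim\ker H_n=\dim\Z_n$.
\item If $n>2\||x|^2V\|_\infty$, then $H_n$ is invertible.
\end{enumerate}
\end{lemma}
\begin{proof}
The unitary $g\mapsto e^{dy/2}g(e^y\omega)$ maps $L^2(\R^d)$ onto $L^2(\R\times\Sf^{d-1})$ and takes $D$ to $-i\partial_y$. Thus $(D+in)^2+\Lambda^2$ is the multiplier with symbol
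\[
\big(\xi+i(n-\kappa_\ell)\big)\big(\xi+i(n+\kappa_\ell)\big).
\]
Since $|n-\kappa_\ell|\ge\frac12$, the modulus of the symbol is at least $\frac12(n+\kappa_\ell)$. For fixed $n$ it is comparable to $\xi^2+\kappa_\ell^2$. The maximal domain of the multiplier is therefore $H^2(\R\times\Sf^{d-1})$, it maps this space isomorphically onto $L^2$, and its inverse has norm at most $2/n$ when $n\geq1$. With \eqref{eq:conj} this proves the first and third statements.

The function $|x|^2V$ is bounded and tends to zero as $y\to\pm\infty$, so it is compact from $H^2$ to $L^2$ of the cylinder. Hence \eqref{eq:conj} is Fredholm of index zero. Its adjoint is the same operator with $n$ replaced by $-n$. The kernel of the adjoint consists of the functions $|x|^{-n-1}\phi\in L^2$ with $H\phi=0$ away from the origin.

For such $\phi$, cutting off a test function on $\{|x|<2\varepsilon\}$ produces an error at most $C\varepsilon^{-2}\int_{|x|<2\varepsilon}|\phi|=O(\varepsilon^{d/2-1})$. So $H\phi=0$ in all of $\R^d$, and $\phi\in\Z_n$.
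\end{proof}

\subsection{Polynomials in time}

Let $\psi_k\in\D_k$ for $k\geq0$, with only finitely many non-zero, and put $w=\sum_kt^k\psi_k$. Then $(\psi_0,\psi_1)\in\E$, and for $x\neq0$
\begin{equation}\label{eq:box}
\Box w=\sum_kt^k\big((k+1)(k+2)\psi_{k+2}-\Delta\psi_k\big).
\end{equation}
On $\Omega$ we have
\[
|\nabla_{t,x}w|\le\sum_k\big(|x|^k|\nabla\psi_k|+k|x|^{k-1}|\psi_k|\big).
\]
The right side is a fixed function in $L^2(\R^d)$ by Lemma \ref{lem:dil}. Consequently
\begin{equation}\label{eq:nonrad}
E(w)=0 .
\end{equation}

\begin{lemma}\label{lem:poly}
Let $F=\sum_{k\le n}t^kF_k$ with $F_k\in\Y_k$ and $1_\Omega F\in L^1L^2$. Then on $\Omega$ we have $\G(1_\Omega F)=\sum_{k\le n}t^k\psi_k$ with $\psi_k\in\D_k$.
\end{lemma}
\begin{proof}
Put $\psi_k=0$ for $k>n$. Since $\D_{k+2}\subset\Y_k$, Lemma \ref{lem:dil} lets us define $\psi_n,\dots,\psi_0$ in turn by
\[
-\Delta\psi_k=F_k-(k+1)(k+2)\psi_{k+2}.
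\]
By \eqref{eq:box}, $w=\sum t^k\psi_k$ solves $\Box w=F$ in $\Omega$. By finite speed of propagation it agrees in $\Omega$ with the global solution having data $(\psi_0,\psi_1)$ and source $1_\Omega F$. That solution is non-radiative by \eqref{eq:nonrad}, so it is $\G(1_\Omega F)$.
\end{proof}

\subsection{Triangularity, completion of proof}

\begin{lemma}\label{lem:key}
The non-radiative solutions of \eqref{eq:wave} are, on $\Omega$, exactly the finite sums $\sum_kt^k\psi_k$ with $\psi_k\in\D_k$ and
\begin{equation}\label{eq:rec}
H_k\psi_k=-(k+1)(k+2)\psi_{k+2},\qquad k\ge0 .
\end{equation}
The data $(\psi_0,\psi_1)$ determine all the $\psi_k$.
\end{lemma}
\begin{proof}
By \eqref{eq:box}, \eqref{eq:nonrad} and finite speed of propagation, each such sum is the restriction to $\Omega$ of a non-radiative solution. The last statement is clear from \eqref{eq:rec}.

For the converse, define $L$ on $X$ by $Lw=-\G(1_\Omega Vw)|_\Omega$. This operator is compact by Lemma \ref{lem:X}. If $u$ is non-radiative, then so is the function $\tilde u$ in the proof of Lemma \ref{lem:R}. Hence $u=Lu$ in $X$.

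Let $X_n\subset X$ consist of the functions $w=\sum_{k\le n}t^kw_k(x)$. All norms on the polynomials of degree at most $n$ on $[-1,1]$ are equivalent, so after scaling
\[
\|w\|_X^2\quad\text{is comparable to}\quad\sum_{k\le n}\int|x|^{2k+1}\langle x\rangle^{-\rho-1}|w_k|^2\,dx .
\]
Thus $X_n$ is closed. Also $Vw_k\in\Y_k$, because $|x|\,|V|^2\le C\langle x\rangle^{-\rho-1}$. By Lemma \ref{lem:poly}, $L$ maps $X_n$ into the sums $\sum_{k\le n}t^k\psi_k$ with $\psi_k\in\D_k$. In particular $LX_n\subset X_n$.

Let $\Pi_n$ be the orthogonal projection onto $X_n$. The union of the $X_n$ is dense by the Stone--Weierstrass theorem, and $L$ is compact. So $\|(\Id-\Pi_n)L\|<1$ for large $n$. Invariance of $X_n$ gives
\[
(\Id-\Pi_n)u=(\Id-\Pi_n)L(\Id-\Pi_n)u ,
\]
and therefore $u\in X_n$. Then $u=Lu$ has coefficients $\psi_k\in\D_k$, and \eqref{eq:rec} follows from \eqref{eq:wave} and \eqref{eq:box}.
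\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If a non-radiative solution has degree $n$, then \eqref{eq:rec} shows that its leading coefficient lies in $\ker H_n$. Lemma \ref{lem:dil} now gives the first statement and the `only if' part of the second. Filtering $\N$ by degree gives the third.

Suppose that $\Z_n\ne0$, with $n$ least among the integers of its parity. Choose $0\ne\psi_n\in\ker H_n$. The operators $H_{n-2},H_{n-4},\dots$ are invertible, so \eqref{eq:rec} determines $\psi_{n-2},\psi_{n-4},\dots$ in turn. Setting the other coefficients equal to zero gives a non-zero non-radiative solution with the parity of $n$. The final claim follows from Lemma \ref{lem:R}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
If $(A,B)\in\Nt$, then $A\in\D_0$ and $B\in\D_1$ by \eqref{eq:ass}, for any choice of vertex. So $\Nt\subset\N(a)\cap\N(b)$ by Lemma \ref{lem:key}.

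Now let $u\neq0$ be non-radiative at both vertices. Its two polynomial expansions agree for small $|t|$ at almost every $x$, so they have the same coefficients $\psi_k$. The sets $\R^d\setminus\{a\}$ and $\R^d\setminus\{b\}$ cover $\R^d$. Hence $\psi_k\in H^2_{\rm loc}(\R^d)$, and \eqref{eq:rec} holds in all of $\R^d$. The weighted bounds at infinity give $\psi_k\in\dot H^1$ for all $k$, and $\psi_k\in L^2$ for $k\geq1$.

Suppose the degree is $n\geq2$. Then $H\psi_n=0$, and so
\[
-n(n-1)\|\psi_n\|^2=\int\big(\nabla\psi_{n-2}\cdot\nabla\bar\psi_n+V\psi_{n-2}\bar\psi_n\big)\,dx=0 ,
\]
a contradiction. Thus $n\le1$ and the data lie in $\Nt$.

Finally, let $R_a$ and $R_b$ be the operators of Lemma \ref{lem:R} for the two vertices. Since $R_a$ is Fredholm, the map $f\mapsto(R_af,R_bf)$ has closed range. Its kernel is $\Nt$, which gives \eqref{eq:two}.
\end{proof}

\begin{rmk}
Every solution $Q\in\dot H^1$ of $-\Delta Q=|Q|^{4/(d-2)}Q$ satisfies $|Q|\le C\langle x\rangle^{2-d}$ \cite{DKM16}. So Theorem \ref{thm:two} applies to $V=-\frac{d+2}{d-2}|Q|^{4/(d-2)}$, with no symmetry or non-degeneracy assumption on $Q$. The region $\{|x|>|t|-\delta\}$ contains $\Omega_a\cup\Omega_b$ for $a,b$ near $0$. Hence, for any $\delta>0$, the energy radiated in this region also controls $\dist(f,\Nt)^2$.
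\end{rmk}

\section{Exceptional vertices}\label{sec:exc}

We now decide when the second cone is needed. In this section $\D_n$ and $H_n$ are formed with weights centred at $a$.

\subsection{Radial potentials and the ground state}

The ground state of the energy-critical wave equation is $Q_0=(1+\frac{|x|^2}{d(d-2)})^{-(d-2)/2}$. The case $a=0$ of the second part of the next result is the estimate of \cite{DKM20}.

\begin{thm}\label{thm:radial}
Let $V$ be smooth and radial, and satisfy \eqref{eq:ass}. No point $a\in\R^d$ is exceptional in either of the following cases:
\begin{enumerate}
\item $H\geq0$ and there are no zero modes;
\item $V=-\frac{d+2}{d-2}Q_0^{4/(d-2)}$.
\end{enumerate}
\end{thm}

The proof uses the Darboux--Crum transformation \cite{Cr}. Given a smooth real function $q$ on $\R$ and $\kappa>0$, a \emph{$\kappa$-solution} is a real solution of $-g''+qg=-\kappa^2g$ with $g'/g\to\kappa$ at $-\infty$.

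\begin{lemma}\label{lem:crum}
Let $g$ be a $\kappa$-solution without zeros.
\begin{enumerate}
\item If $h$ is a $\mu$-solution with $\mu\ne\kappa$, then $\tilde h=g(h/g)'$ is a $\mu$-solution for the potential $q-2(\ln|g|)''$. If $\mu>\kappa$, then $|h/g|$ is increasing and neither $h$ nor $\tilde h$ has a zero.
\item If $h_i$ are $\mu_i$-solutions with $\kappa<\mu_2<\dots<\mu_p$, then no non-trivial combination of $g,h_2,\dots,h_p$ has a zero of order at least $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Wronskian $w=gh'-g'h=g\tilde h$ tends to zero at $-\infty$ and satisfies
\begin{equation}\label{eq:wr}
w'=(\mu^2-\kappa^2)gh .
\end{equation}
So $\tilde h'=(\mu^2-\kappa^2)h-(g'/g)\tilde h$, and differentiating once more gives the equation for $\tilde h$. At $-\infty$ we have $\tilde h/h\to\mu-\kappa$, and hence $\tilde h'/\tilde h\to\mu$.

Let $\mu>\kappa$, and take $g$ and $h$ positive near $-\infty$. By \eqref{eq:wr}, $w>0$ up to the first zero of $h$. So $h/g$ increases, and there is no such zero.

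The map $h\mapsto\tilde h$ annihilates $g$ and lowers the order of a zero by one. The second statement follows by induction on $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:radial}]
The degree $\ell$ component of a smooth solution of $H\phi=0$ has the form $r^{-(d-2)/2}g_\ell(\ln r)Y_\ell(\omega)$. Here $g_\ell$ is a $\kappa_\ell$-solution for $q(y)=e^{2y}V(e^y)$. Since $q$ decays exponentially, $g_\ell$ is asymptotic at $+\infty$ to a non-zero multiple of $e^{\pm\kappa_\ell y}$. The minus sign gives a zero mode, and the plus sign gives growth like $r^\ell$.

In the first case $g_0$ has no zeros by Sturm's oscillation theorem, and hence no $g_\ell$ has zeros.

In the second case $g_0$ and $g_1$ come from the zero modes $Z_0=\frac{d-2}2Q_0+x\cdot\nabla Q_0$ and $Z_i=\partial_iQ_0$. Thus $g_0$ has exactly one zero and $g_1$ has none. For $\ell\geq2$, Lemma \ref{lem:crum} shows that $g_\ell$ has no zeros and that $|g_\ell/g_1|$ increases. So these $\ell$ give no further zero modes.

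Put $j=n-\frac{d-3}2$. For an integer $k$, the function $|x-a|^{k-n-1}$ is square integrable near $a$ exactly when $k\ge j$, and near infinity exactly when $k<j$. Assume that $j\geq1$ in the first case and $j\geq2$ in the second. We claim that $\Z_n(a)=0$.

An element $\phi$ of $\Z_n(a)$ has only components of degree $\ell<j$, and vanishes to order at least $j$ at $a$. If $a=0$, this forces $\phi=0$. Otherwise let $\vartheta$ be the polar angle measured from $a$. Integrate $\phi$ against a spherical harmonic of degree $m<j$ in the remaining angles. The result is
\[
r^{-(d-2)/2}\sin^m\vartheta\sum_{\ell=m}^{j-1}c_\ell\,g_\ell(\ln r)\,C_{\ell-m}(\cos\vartheta),
\]
where the $C_{\ell-m}$ are Gegenbauer polynomials of index $\kappa_m$, so that $C_{\ell-m}(1)\neq0$. This function vanishes to order at least $j$ at $(r,\vartheta)=(|a|,0)$. Taking $m$ derivatives in $\vartheta$ at $\vartheta=0$, we see that $\sum_\ell c_\ell C_{\ell-m}(1)g_\ell$ has a zero of order at least $j-m$. If $g_m$ has no zeros, Lemma \ref{lem:crum} gives $c_\ell=0$ for all $\ell$.

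This leaves $m=0$ in the second case, where we first transform with $g=g_1$. The Wronskian of $g_1$ and $g_0$ vanishes at $\pm\infty$, and by \eqref{eq:wr} its derivative changes sign once. So $\tilde g_0$ has no zeros. Lemma \ref{lem:crum} applied to $\tilde g_0,\tilde g_2,\dots,\tilde g_{j-1}$ gives $c_\ell=0$ for $\ell\ne1$, and then $c_1=0$. The claim follows.

In the first case $\Z_n(a)=0$ also for $j\le0$, as there are no zero modes. Theorem \ref{thm:main} finishes that case.

In the second case, $\Z_n(a)$ is the span of $Z_0,\dots,Z_d$ when $j\le0$. When $j=1$ it is the subspace of this span vanishing at $a$, which has dimension $d$ because the $Z_i$, $0\le i\le d$, have no common zero. On the other hand $Z_0\in\D_n$ for $j\le0$, and $Z_1,\dots,Z_d\in\D_n$ for $j\le1$. Since $\dim\ker H_n=\dim\Z_n(a)$, every $\ker H_n$ consists of zero modes.

Suppose a non-radiative solution has degree $n\ge2$. Then $j\le1$, and its leading coefficient $Z$ is a zero mode, so $Z\in\Z_{n-2}(a)$. By \eqref{eq:rec}, $Z$ lies in the range of $H_{n-2}$. Lemma \ref{lem:dil} gives $\int|Z|^2=0$, a contradiction. So the degree is at most one and the data lie in $\Nt$.
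\end{proof}

The local rigidity theorem of \cite{DKM20} in dimension three therefore holds for every vertex. In the next statement all functions are real.

\begin{cor}
Let $d=3$ and $a\in\R^3$. For data close enough to $(Q_0,0)$ in $\E$, the equation $\Box u=u^5$ has a solution on all of $\Omega_a$. If $E_a(u)=0$, then the data are those of a translated, dilated and Lorentz transformed ground state.
\end{cor}
\begin{proof}
Write $u=Q_0+v$, and consider $\Box v=F(v):=1_{\Omega_a}((Q_0+v)^5-Q_0^5)$ with data $f$. We have $1_{\Omega_a}Q_0\in L^5L^{10}$, so $F$ is a polynomial map from $L^5L^{10}$ to $L^1L^2$. The linearised equation is uniquely solvable in $L^5L^{10}$ by the Strichartz and Gronwall inequalities. The implicit function theorem gives a solution $v$ depending smoothly on small $f$.

Then $\Phi(f)=f+JF(v)$ is smooth, $E_a(u)=\|\Phi(f)\|^2$ and $\Phi'(0)=R_a$. By Theorem \ref{thm:radial}, $\ker R_a$ is spanned by $(Z_i,0)$ for $0\le i\le3$ and $(0,Z_i)$ for $1\le i\le 3$. So near $0$ the zeros of $\Phi$ lie in a seven-dimensional manifold. The transformed ground states are non-radiative, and their data form a continuous injective seven-parameter family. By invariance of domain they fill a neighbourhood of $0$ in that manifold.
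\end{proof}

\subsection{Compactly supported potentials in dimension 3}

Let $d=3$, and let $V$ be bounded, compactly supported and without zero modes. Then $H:\dot H^1\to\dot H^{-1}$ is Fredholm of index zero and injective, hence invertible. For a harmonic polynomial $p$ put
\[
\phi_p=p-H^{-1}(Vp).
\]
This is the unique solution of $H\phi=0$ with $\phi-p\to0$ at infinity.

If $\phi\in\Z_n(a)$, then $p=\phi+(-\Delta)^{-1}V\phi$ is harmonic and $\langle x\rangle^{-n-1}p\in L^2$. So $p$ is a polynomial of degree less than $n$, and $\phi=\phi_p$. For smooth $V$ we conclude that
\begin{equation}\label{eq:jets}
\Z_n(a)=\{\phi_p:\ \deg p<n,\ \partial^\alpha\phi_p(a)=0\text{ for }|\alpha|<n\}.
\end{equation}

\begin{thm}\label{thm:cpt}
Let $V\in C_c^\infty(\R^3)$ have no zero modes.
\begin{enumerate}
\item Almost no point of the unbounded component of $\R^3\setminus\operatorname{supp}V$ is exceptional.
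\item If $H$ has a negative eigenvalue, then $\phi_1$ has zeros and each of them is exceptional.
\end{enumerate}
\end{thm}
\begin{proof}
Fix $n$. For homogeneous $p$ we have $\lambda^{-\deg p}\phi_p(\lambda x)\to p(x)$ as $\lambda\to\infty$, together with all derivatives, near the unit vector $e_1$. A polynomial of degree less than $n$ is determined by its derivatives of order less than $n$ at $e_1$. So the linear map $p\mapsto(\partial^\alpha\phi_p(a))_{|\alpha|<n}$ in \eqref{eq:jets} is injective when $a=\lambda e_1$ and $\lambda$ is large. Its Gram determinant is real analytic in $a$ off the support of $V$, so it vanishes only on a null subset of the unbounded component. Taking the union over $n$ and applying Theorem \ref{thm:main} proves the first statement.

If $\phi_1$ has no zeros, then $\langle Hg,g\rangle=\int\phi_1^2|\nabla(g/\phi_1)|^2\geq0$ for all $g\in C_c^\infty$, so there is no negative eigenvalue. If $\phi_1(a)=0$, then $\phi_1\in\Z_1(a)$.
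\end{proof}

In the second case the non-radiative solution is $tG(x,a)$ on $\Omega_a$, where $G$ is the kernel of $H^{-1}$. The condition $\phi_1(a)=0$ says that $G(\cdot,a)$ has no monopole term at infinity.

\subsection{A repulsive example}

Bound states are not the only source of exceptional vertices. Let $\Theta(a)$ be the determinant of the $4\times4$ matrix with rows $(\phi_p(a),\nabla\phi_p(a))$ for $p=1,x_1,x_2,x_3$. By \eqref{eq:jets}, $\Z_2(a)\neq0$ exactly when $\Theta(a)=0$. Where $\phi_1\neq0$ we have
\begin{equation}\label{eq:jac}
\Theta=\phi_1^4\det\big(\partial_k(\phi_{x_i}/\phi_1)\big)_{i,k},
\end{equation}
so $\Theta\to1$ at infinity. Let $B_r$ be the open ball of radius $r$ about the origin.

\begin{thm}\label{thm:example}
There is a potential $0\le V\in C_c^\infty(B_2)$ for which $\Theta$ takes a negative value. Every real potential in $C_c^\infty(B_2)$ sufficiently close to $V$ in the uniform norm has this property too, and has neither bound states nor zero modes. For all these potentials the set $\{a:\Z_2(a)\neq0\}$ disconnects $\R^3$.
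\end{thm}
\begin{proof}
The potential will be a high barrier on the unit ball, crossed by two interlocking tunnels. Let $b_\pm=(\mp\frac14,0,0)$. Let $\gamma_+$ consist of the two segments joining $b_+$ to $(\frac35,\pm\frac45,0)$, and $\gamma_-$ of the two segments joining $b_-$ to $(-\frac35,0,\pm\frac45)$. These sets are disjoint.

Let $\mathcal T_\pm$ be their open $\delta$-neighbourhoods, and put $A_\pm=\overline{\mathcal T_\pm}\cap\Sf^2$. Fix $\delta$ so small that the closures of $\mathcal T_\pm$ are disjoint, $\pm y_1\geq\frac12$ on $A_\pm$, and the area $|A_-|$ is less than $\pi$. Put
\[
O=\overline{B_1}\setminus(\mathcal T_+\cup\mathcal T_-),\qquad V_\lambda=\lambda1_O .
\]
We first show that, for large $\lambda$,
\begin{equation}\label{eq:signs}
\phi_{x_1}(b_+)>0>\phi_{x_1}(b_-).
\end{equation}
The map $(x_1,x_2,x_3)\mapsto(-x_1,x_3,x_2)$ preserves $O$ and exchanges $b_\pm$. So the first inequality suffices.

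Let $\zeta\geq0$ be smooth, radial about $b_+$, of integral one and supported in a small ball in $\mathcal T_+\cap B_1$. Let $h_\lambda\in\dot H^1$ solve $(-\Delta+V_\lambda)h_\lambda=\zeta$. Then $h_\lambda\geq0$. The function $g=x_1(1-|x|^{-3})1_{\{|x|>1\}}$ satisfies $V_\lambda g=0$ and $\Delta g=3y_1\,dS$, where $dS$ is area measure on $\Sf^2$. Hence $\phi_{x_1}-g$ is the solution in $\dot H^1$ of $(-\Delta+V_\lambda)v=3y_1\,dS$. The mean value property and the symmetry of $-\Delta+V_\lambda$ give
\begin{equation}\label{eq:dipole}
\phi_{x_1}(b_+)=\int\zeta\phi_{x_1}\,dx=3\int_{\Sf^2}y_1h_\lambda\,dS .
\end{equation}

The quantity $\|\nabla h_\lambda\|^2+\lambda\int_Oh_\lambda^2$ is bounded. So as $\lambda\to\infty$, $h_\lambda$ converges weakly in $\dot H^1$ to the unique $h$ that vanishes on $O$ and satisfies
\begin{equation}\label{eq:weak}
\int\nabla h\cdot\nabla k=\int\zeta k\qquad\text{for all }k\in\dot H^1\text{ vanishing on }O .
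\end{equation}
The trace of $h$ on $\Sf^2$ is supported in $A_+\cup A_-$. On the connected open set $\R^3\setminus O$ the function $h$ is non-negative, superharmonic and not zero, so it is positive there. Put $I_\pm=\int_{A_\pm}h\,dS$. Then $I_+>0$.

Outside the ball we have $h=h_++h_-$, where $h_\pm$ is the decaying harmonic extension of $h1_{A_\pm}$. Define $k=h1_{\mathcal T_-}$ in $B_1$ and $k=h_-$ outside. This function is admissible in \eqref{eq:weak}, because inside the ball it is $h$ times a smooth cutoff. Also $\zeta k=0$. By the exterior Poisson formula, for $y\in A_-$,
\[
\partial_rh_+(y)=\frac1{2\pi}\int_{A_+}\frac{h(z)}{|y-z|^3}\,dS(z)\le\frac{I_+}{2\pi}.
\]
So \eqref{eq:weak} gives
\[
\|\nabla k\|^2=-\int_{|x|>1}\nabla h_+\cdot\nabla h_-=\int_{A_-}h\,\partial_rh_+\,dS\le\frac{I_+I_-}{2\pi}.
\]
The eigenvalues of the exterior Dirichlet-to-Neumann map are at least $1$, so $\|k\|_{L^2(\Sf^2)}\le\|\nabla k\|$. Hence $I_-^2\le|A_-|I_+I_-/2\pi$, and therefore $I_-<I_+/2$. It follows that $\int y_1h\,dS\geq\frac12I_+-I_->0$. With \eqref{eq:dipole} this proves \eqref{eq:signs} for large $\lambda$.

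On $\overline{B_2}$ the function $\phi_p$ solves $\phi+(-\Delta)^{-1}V\phi=p$. So it depends continuously on $V$, as a map from $L^2(B_2)$ to $C(\overline{B_2})$ and from $L^\infty(B_2)$ to $C^1(\overline{B_2})$, near any potential without zero modes. Mollifying $V_\lambda$ radially gives a smooth $V\geq0$, even in $x_2$ and in $x_3$, for which \eqref{eq:signs} still holds.

The maximum principle gives $\phi_1>0$. By \eqref{eq:signs}, there is a point $b$ between $b_+$ and $b_-$ where $\partial_1(\phi_{x_1}/\phi_1)<0$. By parity, the matrix in \eqref{eq:jac} is diagonal on the $x_1$-axis. For $i=2,3$ the function $\phi_{x_i}$ is odd in $x_i$, and it is positive for $x_i>0$ by the maximum principle. Hopf's lemma shows that the other two diagonal entries are positive. Thus $\Theta(b)<0$.

This inequality survives small uniform perturbations of $V$ supported in $B_2$. By Hardy's inequality, so does the bound $H\ge-\frac12\Delta$, which excludes bound states and zero modes. Since $\Theta\to1$ at infinity, its zero set separates $b$ from infinity.
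\end{proof}

\section{The Newton--Marchenko equation as a Toeplitz problem}\label{sec:newton}

In this section $V\in C_c^\infty(\R^3)$, and $H$ has neither negative eigenvalues nor zero modes. We fix $a\in\R^3$ and use it as the origin of the translation representation.

We recall the following facts from \cite[Chapters IV and VI]{LP}. The conserved energy of \eqref{eq:wave} defines an equivalent norm on $\E$. There are wave operators $W_\pm$, unitary from the free norm onto this one, such that the solution with data $W_\pm f$ is asymptotic to the free wave with data $f$ as $t\to\pm\infty$. The scattering operator $S=W_+^{-1}W_-$ is a convolution in $s$, and its symbol is the Schr\"odinger scattering matrix of $V(\cdot+a)$. Time reversal $\tau(f_0,f_1)=(f_0,-f_1)$ acts by $h(s,\omega)\mapsto h(-s,-\omega)$, and satisfies
\begin{equation}\label{eq:tau}
\tau P\tau=\Id-P,\qquad\tau W_\pm=W_\mp\tau,\qquad\tau S=S^*\tau .
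\end{equation}
On $\Ran P=L^2(\R^+\times\Sf^2)$ we consider the Toeplitz and Hankel operators
\[
T_a=PSP,\qquad M_a=P\tau SP .
\]

Newton's method \cite{Ne80,Ne89} is as follows. Write the outgoing scattering solution at the point $a$ as
\[
e^{-ik\omega\cdot a}\psi(k,\omega,a)=1+\int_0^\infty e^{iks}\eta_a(s,\omega)\,ds .
\]
With $\delta_0$ the Dirac mass at $s=0$, the relation between incoming and outgoing solutions reads $\tau S(\delta_0+\eta_a)=\delta_0+\eta_a$. Its restriction to $s>0$ is the generalised Marchenko equation
\begin{equation}\label{eq:NM}
\eta_a=P\tau(S-\Id)\delta_0+M_a\eta_a ,
\end{equation}
whose coefficients depend only on the scattering matrix and on $a$. If \eqref{eq:NM} determines $\eta_a$, then one recovers the potential from $V(a)=-2\omega\cdot\nabla_a\eta_a(0+,\omega)$.

\begin{thm}\label{thm:newton}
Under the assumptions of this section,
\begin{equation}\label{eq:toep}
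R_aW_-=\Id+P(S-\Id).
\end{equation}
The operator $T_a$ is Fredholm of index zero, and $W_-$ maps its kernel onto $\N(a)$. Moreover, $\Id-M_a$ is invertible if and only if $\Z_n(a)=0$ for all even $n$, and $\Id+M_a$ is invertible if and only if $\Z_n(a)=0$ for all odd $n$.
\end{thm}
\begin{proof}
Let $u$ have data $W_-f$. Let $\tilde u$ be as in the proof of Lemma \ref{lem:R}, with asymptotic free data $\tilde f_\pm$. The functions $u$ and $\tilde u$ agree in $\Omega_a$. So Lemma \ref{lem:free} gives $P\tilde f_+=PSf$ and $(\Id-P)\tilde f_-=(\Id-P)f$. By \eqref{eq:J} this is \eqref{eq:toep}.

The right side of \eqref{eq:toep} is block triangular, with diagonal entries $T_a$ and $\Id$. The left side is Fredholm of index zero with kernel $W_-^{-1}\N(a)$. This proves the statements about $T_a$.

By \eqref{eq:tau}, $\tau S$ is a self-adjoint unitary. So $M_a$ is a self-adjoint contraction, and on $\Ran P$
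\begin{equation}\label{eq:M2}
\Id-M_a^2=T_a^*T_a .
\end{equation}
Thus $\Id\mp M_a$ is self-adjoint and Fredholm, and its kernel is contained in $\ker T_a$. For $f\in\ker T_a$ we have $M_af=\tau Sf$, while $W_-\tau Sf=\tau W_-f$. Hence $M_af=\pm f$ exactly when the non-radiative solution with data $W_-f$ is even or odd in $t$, respectively. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{rmk}
Since $R_a-\Id$ is compact, \eqref{eq:toep} is the formula of \cite{AR} with the Hardy projection in place of $\varphi(D)$. Theorem \ref{thm:newton} supplements the resulting index with a description of the kernel. The scattering matrix involves all energies, yet the invertibility of $T_a$ is decided at energy zero.
\end{rmk}

A canonical Wiener--Hopf factorisation of $S$ is one of the form $S=S_1S_2$ with bounded invertible convolution operators, where $S_2^{\pm1}$ preserve $\Ran P$ and $S_1^{\pm1}$ preserve $\ker P$. This is the case in which all partial indices vanish, and it is what a Jost operator provides when there are no bound states \cite{AvdM,Ne90}. Such a factorisation makes $T_a=(PS_1P)(PS_2P)$ invertible.

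\begin{cor}
Let $V\in C_c^\infty(\R^3)$ have neither bound states nor zero modes. Then $\|M_a\|<1$, so that \eqref{eq:NM} is uniquely solvable by iteration, for almost every $a$ in the unbounded component of $\R^3\setminus\operatorname{supp}V$. If $V$ is radial, this holds for every $a\in\R^3$.
\end{cor}
\begin{proof}
At these points $T_a$ is invertible by Theorems \ref{thm:radial}, \ref{thm:cpt} and \ref{thm:newton}. Now use \eqref{eq:M2}.
\end{proof}

\begin{cor}
For each potential of Theorem \ref{thm:example} there is a set of points $a$, disconnecting $\R^3$, at which \eqref{eq:NM} has infinitely many solutions. At these points the scattering matrix of $V(\cdot+a)$ has no canonical factorisation, although its total index is zero and there are no bound states.
\end{cor}
\begin{proof}
At these points $\Z_2(a)\neq0$. So Theorem \ref{thm:newton} gives $0\neq\ker(\Id-M_a)\subset\ker T_a$.
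\end{proof}

Our constants come from compactness, and we have not estimated their dependence on $V$ or on the vertices. In even dimensions the symbol in Lemma \ref{lem:dil} has real zeros, and the free inequality already fails \cite{CKS}. The invariance of polynomials in time also uses that the potential is static, so the classification of large non-radiative solutions of the nonlinear equation is not addressed here.

\end{document}
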